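\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\linspan}{span}
\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Predimension and independence in group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We treat rank as a predimension on the subgroups of a free group and on the left ideals of its group algebra, and compare the two. We prove that the primitivity rank is the same in both settings, over every field, as conjectured by Ernst-West, Puder and Seidel. We also prove Jaikin-Zapirain's conjecture that locally indicable groups are $L^2$-subgroup rigid, and its analogue for free groups in every characteristic. The resulting independence relation on a free group is characterised by strong free amalgamation.
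\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Predimensions and independence}

Predimensions entered model theory with Hrushovski's constructions \cite{Hr}. A substructure is called strong if no extension of it has smaller predimension. An exponential field carries both a predimension and a pregeometry, the latter coming from the linear algebra of derivations \cite{Ki}. Aslanyan, Henderson, Kamsma and Kirby \cite{AHKK} organise independence in exponential fields around the comparison of the two. Closed subfields are strong, dimension is the least value of the predimension, and independence over a closed subfield means generating a free amalgam which is strong \cite[Proposition~6.2 and Theorem~1.6]{AHKK}. So a relation defined by linear algebra has a description in which the linear algebra has disappeared.

We carry this scheme over to groups. On a free group $F$ the predimension is rank. The linear algebra comes from the group algebra $K[F]$ over a field $K$, whose left ideals are free modules and so also have a rank. Each subgroup $H$ gives a left ideal $I_H$ of the same rank, generated by the elements $h-1$ for $h\in H$. There are far more ideals than subgroups, and they vary with $K$. Several open problems ask whether the extra ideals can ever achieve a smaller predimension than subgroups do. We show that they cannot.

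\subsection{The main theorems}

The first problem concerns the least predimension of an extension which is not free.

\begin{definition}
Let $H$ be a non-trivial finitely generated subgroup of a free group $F$. Its \emph{primitivity rank} and \emph{$K$-primitivity rank} are
\begin{align*}
\pi(H)&=\min\{\rk L : H\leq L\leq F,\ H\text{ is not a free factor of }L\},\\
\pi_K(H)&=\min\{\rk N : I_H\subseteq N\subsetneq K[F],\ I_H\text{ is not a direct summand of }N\},
\end{align*}
where $N$ ranges over left ideals and $\min\emptyset=\infty$. For $w\in F$ we write $\pi(w)$ and $\pi_K(w)$ when $H=\langle w\rangle$.
\end{definition}

The primitivity rank is due to Puder \cite{Pu}. By work of Puder and Parzanchevski \cite{PP}, it governs the expected number of fixed points of a word in random permutations. Ernst-West, Puder and Seidel \cite{EPS} introduced $\pi_K(w)$, for finite $K$, in their study of words in random invertible matrices. They showed that $\pi_K(w)\leq\pi(w)$, with equality for proper powers and for words in two letters, and conjectured that equality always holds. Jaikin-Zapirain \cite[Conjecture~3]{Ja} extended the conjecture to subgroups.

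\begin{theorem}\label{thm:prim}
For every field $K$ and every non-trivial finitely generated subgroup $H$ of a free group, $\pi_K(H)=\pi(H)$.
\end{theorem}

The second problem concerns closure, and makes sense for any \emph{locally indicable} group $G$, that is, one whose non-trivial finitely generated subgroups all map onto $\mathbb Z$. Suppose $K[G]$ has a Hughes-free division ring of fractions $D$. This is always so in characteristic zero, and for free groups it is so in every characteristic. Linear dependence over $D$ gives a pregeometry $\cl$ on $G$, with a dimension $d$ and an independence relation $\ind$. The definitions are in section~2.

\begin{theorem}\label{thm:rigid}
Let $G$ be locally indicable, and suppose $K[G]$ has a Hughes-free division ring of fractions $D$. For every subgroup $H$, the kernel of the natural map
\[ I_G/I_H\longrightarrow D\otimes_{K[G]}(I_G/I_H) \]
is $I_{\cl(H)}/I_H$.
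\end{theorem}

For $K=\mathbb Q$ this says that $G$ is \emph{$L^2$-subgroup rigid}. Jaikin-Zapirain \cite{Ja} introduced that property and proved it for free groups, over $\mathbb F_2$ and in characteristic zero, thereby settling the inertia conjecture of Dicks and Ventura. He conjectured it for free groups in odd characteristic and for all locally indicable groups \cite[Conjectures~1 and~4]{Ja}. Theorem~\ref{thm:rigid} proves both.

We call a finitely generated $H\leq F$ \emph{strong} if $\rk L\geq\rk H$ whenever $H\leq L\leq F$. (Group theorists say \emph{compressed}.) We obtain the same picture as for exponential fields.

\begin{theorem}\label{thm:ind}
Let $F$ be a free group and $K$ any field.
\begin{enumerate}
\item For finite $X\subseteq F$ we have $d(X)=\rk\cl(X)=\min\{\rk L: X\subseteq L\leq F\}$. In particular, $\cl$ and $\ind$ do not depend on $K$.
\item If $C$ is closed and $A,B$ are strong subgroups containing $C$, then
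\[ A\ind_C B\quad\Longleftrightarrow\quad \langle A,B\rangle=A*_CB\text{ and }\langle A,B\rangle\text{ is strong}. \]
\end{enumerate}
\end{theorem}

Part (1) is in \cite{Ja} for $\mathbb F_2$ and for characteristic zero. The comparison with odd characteristic is the subject of Conjecture~2 there.

\subsection{Overview of the paper}

Section~2 gives the background. Theorem~\ref{thm:prim} is proved in section~3, Theorem~\ref{thm:rigid} in section~4, and Theorem~\ref{thm:ind} in section~5. Section~3 is independent of the two which follow it.

What we take from \cite{AHKK} is the language of predimension and the form of Theorem~\ref{thm:ind}, which recognises independence as free amalgamation. In section~3 the main tool is Kneser's theorem for codes \cite{MZ}, used as the Hopf lemma is used in the classical proof of Clifford's theorem for curves. In section~4 it is the comultiplication $x\mapsto x\otimes x$, together with the induction on complexity of Hughes \cite{Hu} and Dicks, Herbera and S\'anchez \cite{DHS}.

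\section{Predimensions and pregeometries}

Modules are left modules unless we say otherwise. Unadorned tensor products are over $K$, and $M^*$ is the dual vector space of $M$.

\subsection{Free group algebras}

For $H\leq G$ we identify $K[G]/I_H$ with the permutation module $K[G/H]$. Then $I_G/I_H$ is the kernel of the augmentation $K[G/H]\to K$.

\begin{fact}\label{fact:fir}
Let $F$ be a free group and $R=K[F]$.
\begin{enumerate}
\item Submodules of free $R$-modules are free \cite{Co,Le69}. For $H\leq F$, the ideal $I_H$ has rank $\rk H$.
\item If $H\leq L\leq F$ with $L$ finitely generated, then $I_H$ is a direct summand of $I_L$ if and only if $H$ is a free factor of $L$ \cite[Chapter~IV]{DD}.
\end{enumerate}
\end{fact}

By (1), every finitely presented $R$-module $T$ has a resolution $0\to R^m\to R^n\to T\to0$. Its \emph{predimension} is
\[ \delta(T)=n-m=\dim K\otimes_RT-\dim\Tor_1^R(K,T), \]
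which is additive in short exact sequences. Also, $I_H$ is a direct summand of a left ideal $N$ exactly when $N/I_H$ is projective.

For subspaces $Z,Z'\subseteq K^Y$, with $Y$ finite, let $ZZ'$ be the span of the coordinatewise products $zz'$. For a subspace $W$ let $\St(W)=\{x\in K^Y:xW\subseteq W\}$. This is a unital subalgebra of $K^Y$, so it consists of the functions which are constant on the parts of some partition of $Y$.

\begin{fact}[Kneser's theorem for codes, {\cite{MZ}}]\label{fact:kneser}
Over any field, non-zero subspaces $Z,Z'\subseteq K^Y$ satisfy
\[ \dim ZZ'\geq\dim Z+\dim Z'-\dim\St(ZZ'). \]
\end{fact}

\subsection{Hughes-free division rings}

Let $G$ be locally indicable, and let $D$ be a division ring generated by $K[G]$. Write $D_J$ for the division subring generated by $K[J]$. Then $D$ is \emph{Hughes-free} if, for each finitely generated $J\leq G$ and each surjection $\varphi:J\to\mathbb Z$, the powers of an element $\tau$ with $\varphi(\tau)=1$ are linearly independent over $D_{\ker\varphi}$.

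\begin{fact}\label{fact:hughes}
A Hughes-free division ring is unique if it exists \cite{Hu}. It exists if $K$ has characteristic zero \cite{JLo} or $G$ is free \cite{Le74}. When it exists, there is a left-invariant order on $G$ for which the left action of $K[G]$ on the space $K((G))$ of series with well-ordered support extends to $D$ \cite[Theorem~8.1 and Corollary~8.3]{Gr}.
\end{fact}

For $K=\mathbb Q$, the ring $D$ is the Linnell ring used to define $L^2$-Betti numbers \cite{JLo}. A \emph{$D$-space} is a left $D$-vector space, regarded as a $K[G]$-module.

\begin{definition}
For $g\in G$ put $\partial g=1\otimes(g-1)\in D\otimes_{K[G]}I_G$. For $X\subseteq G$ let
\[ d(X)=\dim_D\linspan\partial X,\qquad \cl(X)=\{g\in G:\partial g\in\linspan\partial X\}. \]
We say $X$ is \emph{closed} if $\cl(X)=X$. We write $A\ind_CB$ if
\[ \linspan\partial(A\cup C)\cap\linspan\partial(B\cup C)=\linspan\partial C. \]
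\end{definition}

Being given by linear dependence, $\cl$ is a pregeometry and $\ind$ is its usual independence relation. Closed sets are subgroups, since $\partial(gh)=\partial g+g\,\partial h$. For a subgroup $H$, the space $D\otimes_{K[G]}(I_G/I_H)$ is the quotient of $D\otimes_{K[G]}I_G$ by $\linspan\partial H$.

\section{The primitivity rank}

Fix a free group $F$ with basis $S$, a non-trivial finitely generated subgroup $H$, and a proper left ideal $N$ of $R=K[F]$, of finite rank, which contains $I_H$ but not as a direct summand. Put
\[ Q=R/N,\qquad T=N/I_H,\qquad s=\delta(T)=\rk N-\rk H. \]
So $Q\neq0$ and $T$ is not projective. We will construct a subgroup $L$, of rank at most $\rk H+s$, which contains $H$ but not as a free factor.

\subsection{Removing the free part}

In a \emph{labelled graph} each edge $e$ has an origin $o(e)$, a terminus $t(e)$ and a label $a_e\in S$. A labelled graph with edge set $E$ and vertex set $V$ has the chain complex
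\[ R\otimes K^{(E)}\longrightarrow R\otimes K^{(V)},\qquad 1\otimes e\longmapsto a_e\otimes o(e)-1\otimes t(e), \]
where $K^{(E)}$ is the vector space with basis $E$. This is functorial for label-preserving maps.

The Schreier graph of a subgroup $L$ has vertex set $F/L$, and an edge labelled $a$ from $gL$ to $agL$ for each coset and each $a\in S$. Its chain complex is a free resolution of $K[F/L]$. The same is true for any connected subgraph containing all the circuits. Let $\Gamma=(V,E)$ be a finite such subgraph of the Schreier graph of $H$, containing the vertex $H$; see \cite{St}. Then $\rk H=|E|-|V|+1$.

For a vertex $p=gH$ let $v_p=g+N\in Q$. Each $v_p$ is non-zero, and $v_{t(e)}=a_ev_{o(e)}$. Let $E_a$ be the set of edges labelled $a$, and consider the spaces of relations
\[ \rho_V=\Big\{x\in K^V:\sum_px_pv_p=0\Big\},\qquad \rho_a=\Big\{x\in K^{E_a}:\sum_ex_ev_{o(e)}=0\Big\}. \]
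Replacing $o(e)$ by $t(e)$ does not change $\rho_a$.

The next lemma rests on the fact that $T$ is a free extension of its part supported on $\Gamma$. A version of this Takahasi-type fact is in \cite{EPS}.

\begin{lemma}\label{lem:finite}
We have $\dim\rho_V-\sum_a\dim\rho_a\leq s$. Moreover, there are a right $R$-module $U$ and elements $u_e\in U$ for $e\in E$, not all zero, such that $\sum_{e\in E_a}u_e\otimes e\in U\otimes\rho_a$ for each $a$, and
\begin{equation}\label{eq:cycle}
\sum_{o(e)=p}u_ea_e=\sum_{t(e)=p}u_e\qquad\text{for each }p\in V.
\end{equation}
\end{lemma}

\begin{proof}
The module $Q$ has the standard free resolution
\[ \mathcal C_Q:\quad\bigoplus_{a\in S}R\otimes Q\longrightarrow R\otimes Q,\qquad (1\otimes q)_a\longmapsto a\otimes q-1\otimes aq. \]
Map the chain complex of $\Gamma$ to $\mathcal C_Q$ by $p\mapsto v_p$ and $e\mapsto(v_{o(e)})_{a_e}$. On $H_0$ this induces the quotient map $R/I_H\to Q$, whose kernel is $T$.

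Let $\mathcal C_0$ be the image of this chain map. Its kernel is the complex $\bigoplus_aR\otimes\rho_a\to R\otimes\rho_V$, which is a resolution of its cokernel $T_0$. Since $H_1(\mathcal C_0)\subseteq H_1(\mathcal C_Q)=0$, the module $T_0$ is the kernel of $R/I_H\to H_0(\mathcal C_0)$. Hence
\[ T/T_0\cong\ker\big(H_0(\mathcal C_0)\to Q\big)\cong H_1(\mathcal C_Q/\mathcal C_0). \]
The terms of $\mathcal C_Q/\mathcal C_0$ are free, so $T/T_0$ is free by Fact~\ref{fact:fir}. Thus $T$ is the direct sum of $T_0$ and a free module. It follows that $\delta(T_0)\leq s$, which is the first statement.

It also follows that $T_0$ is not projective. Being finitely presented, it is not flat, so $\Tor_1^R(U,T_0)\neq0$ for some $U$. A non-zero element of this group is a non-zero element of the kernel of $\bigoplus_aU\otimes\rho_a\to U\otimes\rho_V$, and this gives the $u_e$.
\end{proof}

\subsection{Systems}

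Let $Y$ be the set of half-edges of $\Gamma$. So each edge $e$ gives an element $e^o$ at the vertex $o(e)$ and an element $e^t$ at $t(e)$. The \emph{star} of a vertex is the set of half-edges at it. For $B\subseteq E$, the \emph{ends} of $B$ are $B^o=\{e^o:e\in B\}$ and $B^t=\{e^t:e\in B\}$. We identify both $K^{B^o}$ and $K^{B^t}$ with $K^B$, and write $Z|_P$ for the projection of $Z\subseteq K^Y$ to $K^P$.

Define two subspaces of $K^Y$:
\begin{align*}
Z_0&=\{\,e^o\mapsto\lambda(u_ea_e),\ \ e^t\mapsto-\lambda(u_e)\ :\ \lambda\in U^*\},\\
Z_0'&=\{\,e^o\mapsto\lambda(v_{o(e)}),\ \ e^t\mapsto\lambda(v_{t(e)})\ :\ \lambda\in Q^*\}.
\end{align*}
Then $Z_0\neq0$, and no coordinate vanishes identically on $Z_0'$. Each letter acts invertibly on $U$ and on $Q$, so for $B\subseteq E_a$ we have
\begin{equation}\label{eq:ends}
Z_0|_{B^o}=Z_0|_{B^t}\qquad\text{and}\qquad Z_0'|_{B^o}=Z_0'|_{B^t}.
\end{equation}

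Suppose we are given a partition $\cA$ of $Y$ refining the partition into stars, a partition $\cB$ of $E$ refining the partition by labels, and a subspace $\rho_B\subseteq K^B$ for each $B\in\cB$. Put $r=\sum_B\dim\rho_B$, and
\begin{align*}
\hat\rho&=\{z\in K^Y: z|_{B^o},z|_{B^t}\in\rho_B\text{ for all }B\in\cB\},\\
Z&=\{z\in\hat\rho: z\text{ sums to zero on each }A\in\cA\},\\
Z'&=\{z'\in\hat\rho^{\perp}: z'\text{ is constant on each }A\in\cA\},
\end{align*}
where $\perp$ refers to the standard bilinear form. Let $\Sigma:K^Y\to K^{\cA}$ be the map which sums over each class. Then $Z$ is the kernel of $\Sigma$ on $\hat\rho$, and $Z'$ is identified with $(\Sigma\hat\rho)^\perp\subseteq K^{\cA}$. We define the \emph{predimension} of the data to be
\[ \delta=r-\dim Z=\dim\Sigma\hat\rho-r. \]
The two expressions agree because $\dim\hat\rho=2r$, and they give
\begin{equation}\label{eq:rr}
\dim Z+\dim Z'=|\cA|-2\delta.
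\end{equation}

\begin{definition}
The data form a \emph{system} if $Z_0\subseteq Z$, $Z_0'\subseteq Z'$, and $\delta\leq s$. The \emph{blocks} of the system are the classes $A\in\cA$ and the ends of the classes $B\in\cB$.
\end{definition}

Systems exist. Take the stars, the non-empty sets $E_a$, and the spaces $\rho_a$. The definition of $\rho_a$ gives $Z_0'\subseteq Z'$. Lemma~\ref{lem:finite} gives $Z_0\subseteq Z$ and, since $\Sigma\hat\rho\subseteq\rho_V$, it also gives $\delta\leq s$.

In any system, every element of $ZZ'$ sums to zero on every block. For $A\in\cA$ this is because $Z'$ is constant on $A$. For an end of $B$ it is because $Z$ and $Z'$ restrict into $\rho_B$ and $\rho_B^\perp$.

\begin{lemma}\label{lem:extremal}
There is a system for which there is no non-empty proper subset of a block on which all elements of $ZZ'$ sum to zero.
\end{lemma}

\begin{proof}
Choose a system with $|\cA|+|\cB|$ maximal and, subject to that, with $r$ minimal.

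First we show that $Z|_{B^o}=Z|_{B^t}=\rho_B$ for each $B\in\cB$. Suppose, say, that $Z|_{B^o}$ has codimension $k>0$ in $\rho_B$, and replace $\rho_B$ by $Z|_{B^o}$. The only new condition on $Z$ is at $B^t$, so $\dim Z$ drops by at most $k$, and $\delta$ does not increase. By \eqref{eq:ends} the new $Z$ still contains $Z_0$, and $Z'$ can only grow. This is a system with smaller $r$, a contradiction.

Next suppose that $ZZ'$ sums to zero on a non-empty proper subset $A_1$ of some $A\in\cA$. Some element of $Z_0'\subseteq Z'$ is a non-zero constant on $A$, so $Z$ itself sums to zero on $A_1$. Split $A$ into $A_1$ and $A\setminus A_1$. This changes neither $Z$ nor $\delta$, and $Z'$ can only grow. So we have a system with more classes, a contradiction.

Finally, suppose that $B\in\cB$ is the disjoint union of non-empty sets $B_1$ and $B_2$, and that $ZZ'$ sums to zero on $B_1^o$. (The case of $B_1^t$ is symmetric.) Then it also sums to zero on $B_2^o$. Put
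\[ \sigma=\rho_B|_{B_1}\oplus\rho_B|_{B_2}\subseteq K^B, \]
and let $k$ be the codimension of $\rho_B$ in $\sigma$. Since $\rho_B=Z|_{B^o}$, our supposition says that
\begin{equation}\label{eq:perp}
\sigma\text{ is orthogonal to }Z'|_{B^o}.
\end{equation}
Replace $B$ by $B_1$ and $B_2$, with the subspaces $\rho_B|_{B_1}$ and $\rho_B|_{B_2}$. Then $r$ increases by $k$, and $Z$ can only grow. By \eqref{eq:perp} and \eqref{eq:ends}, $\sigma$ is orthogonal to $Z_0'$ at both ends of $B$, so the new $Z'$ contains $Z_0'$.

Since the old $Z'$ is $(\Sigma\hat\rho)^\perp$, it follows from \eqref{eq:perp} that $\Sigma$ maps the copy of $\sigma$ at $B^o$ into the old $\Sigma\hat\rho$. So only the copy at $B^t$ can enlarge $\Sigma\hat\rho$, and it adds at most $k$ to the dimension. Hence $\delta=\dim\Sigma\hat\rho-r$ does not increase. Again we have a system with more classes, a contradiction.
\end{proof}

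\subsection{From ideals to subgroups}

Fix a system as in Lemma~\ref{lem:extremal}. Let $\overline\Gamma$ be the labelled graph obtained from $\Gamma$ by identifying the edges in each class $B\in\cB$, together with their corresponding endpoints. It is connected, and its edge set is $\cB$.

\begin{proposition}\label{prop:rank}
The fundamental group of $\overline\Gamma$ has rank at most $\rk H+s$.
\end{proposition}

\begin{proof}
Form a bipartite graph $\Omega$ with a node for each $A\in\cA$, a node for each of the $2|\cB|$ ends, and edge set $Y$. A half-edge joins its class in $\cA$ to the end which contains it. Let $m$ be the number of connected components of $\Omega$.

Put $W=ZZ'$. Its elements sum to zero at every node, so $W$ lies in the cycle space of $\Omega$, and
\begin{equation}\label{eq:upper}
\dim W\leq2|E|-|\cA|-2|\cB|+m.
\end{equation}

Let $P$ be a part of the partition of $Y$ given by $\St(W)$. Multiplication by the indicator function of $P$ preserves $W$, so $W$ sums to zero on the intersection of $P$ with any block. By Lemma~\ref{lem:extremal}, every block is contained in $P$ or disjoint from it. So $P$ is a union of edge sets of components of $\Omega$, and $\dim\St(W)\leq m$. Now Fact~\ref{fact:kneser} and \eqref{eq:rr} give
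\begin{equation}\label{eq:lower}
\dim W\geq|\cA|-2\delta-m.
\end{equation}
Comparing \eqref{eq:upper} with \eqref{eq:lower}, we get $|\cB|-m\leq\delta+|E|-|\cA|$.

The vertices of $\overline\Gamma$ are the components of the graph obtained from $\Omega$ by merging the nodes $A\in\cA$ which lie in a common star. This takes $|\cA|-|V|$ mergers, so $\overline\Gamma$ has at least $m-|\cA|+|V|$ vertices. Hence its fundamental group has rank at most
\[ 1+|\cB|-m+|\cA|-|V|\ \leq\ 1+\delta+|E|-|V|\ \leq\ \rk H+s.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prim}]
Fact~\ref{fact:fir} gives $\pi_K(H)\leq\pi(H)$, using the ideals $I_L$.

For the other inequality, let $N$ be as above. Let $L$ be the image in $F$ of the fundamental group of $\overline\Gamma$, based at the image of the vertex $H$. Then $H\leq L$, and $\rk L\leq\rk N$ by Proposition~\ref{prop:rank}. The natural map from $\Gamma$ to the Schreier graph of $L$ factors through $\overline\Gamma$. It remains to show that $H$ is not a free factor of $L$.

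Make $M=U\otimes Q$ a right module by $(u\otimes q)g=ug\otimes g^{-1}q$. Tensor the chain complex of $\Gamma$ with $M$ over $R$, and consider the $1$-chain
\[ \zeta=\sum_{e\in E}(u_e\otimes v_{t(e)})\,e. \]
It is non-zero, because some $u_e$ is non-zero and every $v_p$ is. The coefficient of $p$ in its boundary is
\[ \Big(\sum_{o(e)=p}u_ea_e-\sum_{t(e)=p}u_e\Big)\otimes v_p, \]
which vanishes by \eqref{eq:cycle}. So $\zeta$ is a non-zero element of $\Tor_1^R(M,R/I_H)$.

In the image of $\zeta$ in $\overline\Gamma$, the coefficient of the edge $B$ is $\sum_{e\in B}u_e\otimes v_{t(e)}$. For $\lambda\in U^*$ and $\lambda'\in Q^*$, the vector $(\lambda(u_e))_{e\in B}$ lies in $\rho_B$ because $Z_0\subseteq Z$, and $(\lambda'(v_{t(e)}))_{e\in B}$ lies in $\rho_B^\perp$ because $Z_0'\subseteq Z'$. So every $\lambda\otimes\lambda'$ kills this coefficient, and it is zero.

Thus $\Tor_1^R(M,R/I_H)\to\Tor_1^R(M,R/I_L)$ is not injective, and so $I_L/I_H$ is not projective. If $H$ were a free factor of $L$ then $I_L/I_H$ would be free. Hence $\pi(H)\leq\rk L\leq\rk N$, as required.
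\end{proof}

\section{Closed subgroups}

In this section $G$ is locally indicable and $D$ is a Hughes-free division ring for $K[G]$. Tensor products of modules carry the diagonal action.

\subsection{Tensor products and extensions}

The use of series in the first lemma follows the approach of Jaikin-Zapirain and Linton \cite{JLi}.

\begin{lemma}\label{lem:tensor}
If $V$ is a $D$-space and $M$ is any $K[G]$-module, then $V\otimes M$ embeds in a $D$-space.
\end{lemma}

\begin{proof}
We may assume $V=D$. By Fact~\ref{fact:hughes}, $D$ embeds in $K((G))$. So $D\otimes M$ embeds in the space $M((G))$ of series $\sum m_hh$ with well-ordered support, on which $g$ acts by $\sum m_hh\mapsto\sum(gm_h)gh$. The bijection $\sum m_hh\mapsto\sum(h^{-1}m_h)h$ turns this into the action $\sum m_hh\mapsto\sum m_h\,gh$. For the latter action, the linear functionals on $M$ embed $M((G))$ in a product of copies of $K((G))$, which is a $D$-space.
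\end{proof}

\begin{proposition}\label{prop:ext}
Let $0\to W\to M\to V\to0$ be an exact sequence of $K[G]$-modules in which $W$ and $V$ are $D$-spaces. Then the action on $M$ extends to $D$, making the sequence $D$-linear. In particular, the sequence splits.
\end{proposition}

\begin{proof}
Let $P$ be the $D$-bimodule $\Hom_K(V,W)$, and let $\Lambda=D\oplus P$ be the ring in which $P$ is an ideal of square zero. Write $x\mapsto\bar x$ for the projection $\Lambda\to D$. Then $x$ is invertible if and only if $\bar x\neq0$.

A $K$-linear splitting of $M$ makes $\Lambda$ act on $M$ by triangular matrices, and the action of $G$ is given by a $K$-algebra map $\theta:K[G]\to\Lambda$ lifting the inclusion into $D$. Let $\Lambda_0$ be the smallest subring which contains the image of $\theta$ and is closed under inverting units of $\Lambda$. It maps onto $D$, and it suffices to show that it does so injectively.

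\emph{Expressions.} We define monomials and sums, and their values $[\,\cdot\,]\in\Lambda$ under $\theta$, by recursion. A \emph{monomial} is a formal product $m=\lambda f_1^{-1}\cdots f_k^{-1}g$, where $\lambda\in K$, $g\in G$, $k\geq0$, and the $f_j$ are sums with invertible values. A \emph{sum} is a finite formal sum of monomials. We can move group elements to the right past $f^{-1}$ by conjugating all the group elements occurring in $f$. So a product of monomials can be rewritten as a monomial, and $\Lambda_0$ is the set of values of sums.

We assign ordinal complexities below $\varepsilon_0$, writing $\oplus$ for the natural sum. For $m$ as above put
\[ e(m)=\omega^{c(f_1)}\oplus\dots\oplus\omega^{c(f_k)},\qquad c(m)=\omega^{e(m)}, \]
and put $c(m_1+\dots+m_l)=c(m_1)\oplus\dots\oplus c(m_l)$. Then $c(f_j)<c(m)$, complexity is unchanged by conjugation, and $e$ is additive on products. Recall that the ordinals below a power of $\omega$ are closed under $\oplus$.

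Call a non-empty sum \emph{reduced} if its first monomial ends in $g=1$ and all the sums inverted in it are reduced. Working outwards and moving group elements to the right, we can write the value of any non-empty sum as $[f]\theta(g)$, with $f$ reduced and of the same complexity.

Suppose, for a contradiction, that there is a sum $f$ with $[f]\neq0$ and $\overline{[f]}=0$. Take $f$ reduced and of least complexity. Let $J$ be the group generated by the group elements occurring in $f$. It is non-trivial, as otherwise $[f]\in K$. Choose a surjection $\varphi:J\to\mathbb Z$.

\emph{Expansion in a central variable.} By Hughes-freeness, $D_J$ is the Ore field of fractions of a skew Laurent polynomial ring over $D_{\ker\varphi}$. So $g\mapsto gt^{\varphi(g)}$ extends to an embedding $\iota:D_J\to D(t)\subseteq D((t))$, where $t$ is central.

For an expression $h$ occurring in $f$, let $h(t)\in\Lambda((t))$ be its value under $g\mapsto\theta(g)t^{\varphi(g)}$. The image of $h(t)$ in $D((t))$ is $\iota(\overline{[h]})$, so all the required inverses exist. Call $h$ \emph{constant} if all its group elements lie in $\ker\varphi$. In that case $h(t)=[h]$.

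We claim that for each non-constant sum $h$ occurring in $f$, including $f$ itself, $h(t)=\sum_i[h_i]t^i$ for some sums $h_i$ with $c(h_i)<c(h)$. We argue by induction on $h$.

First suppose the claim holds for $h$, and that $h$ is inverted in $f$. Let $i_0$ be least with $\overline{[h_{i_0}]}\neq0$. By the minimality of $f$ we have $[h_i]=0$ for $i<i_0$. Expanding $h(t)^{-1}$ as a geometric series, we see that each of its coefficients is a finite sum of products of $-1$, $[h_{i_0}]^{-1}$ and the $[h_i]$. Every sum inverted in such a product has complexity less than $c(h)$. So each coefficient is the value of a sum of monomials $m'$ with $e(m')<\omega^{c(h)}$.

Now let $m=\lambda f_1^{-1}\cdots f_k^{-1}g$ be a monomial, and assume the claim for the non-constant $f_j$. If all the $f_j$ are constant then $m(t)=[m]t^{\varphi(g)}$. Otherwise, by the previous paragraph, each coefficient of $m(t)$ is the value of a sum of monomials $m'$ with $e(m')<e(m)$. Such a sum has complexity less than $c(m)$.

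So for a sum $h$ of such monomials we get $c(h_i)\leq c(h)$. Equality requires every monomial of $h$ to have all its $f_j$ constant and $\varphi(g)=i$. Since $h$ is reduced, this forces $i=0$ and $h$ constant. This proves the claim.

The sum $f$ is not constant, and $f(t)$ has image $\iota(0)=0$ in $D((t))$. So $\overline{[f_i]}=0$ for all $i$, and by minimality $[f_i]=0$. Thus $f(t)=0$.

\emph{Specialisation to $t=1$.} Let $O=D(t)\cap D[[t-1]]$ be the ring of rational functions with no pole at $1$. In $\Lambda$ and in $\Lambda((t))$, inverses are given by $(a,\beta)^{-1}=(a^{-1},-a^{-1}\beta a^{-1})$. So by induction on $h$ there are finitely many $a,a_j,b_j\in O$ and $\beta_j\in P$ such that
\[ h(t)=\Big(a,\sum_ja_j\beta_jb_j\Big)\qquad\text{and}\qquad[h]=\Big(a(1),\sum_ja_j(1)\beta_jb_j(1)\Big). \]
Apply this to $f$. Choose non-zero $p,q\in D[t]$, of least degree, such that all the $pa_j$ and $b_jq$ are polynomials. Then $p(1)\neq0$, since otherwise we could divide $p$ by $t-1$, and likewise $q(1)\neq0$. As $f(t)=0$, the polynomial $\sum_j(pa_j)\beta_j(b_jq)\in P[t]$ is zero. Evaluating at $1$ and cancelling $p(1)$ and $q(1)$, we get $[f]=0$. This is the required contradiction.
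\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Write $X=G/H$, $\Delta=I_G/I_H\subseteq K[X]$, and $V=D\otimes_{K[G]}\Delta$. Let $T$ be the kernel of $\Delta\to V$. Every module map from $\Delta$ to a $D$-space factors through $V$, and so kills $T$.

Let $A$ be the pushout of $K[X]$ along $\Delta\to V$. We have an exact sequence
\[ 0\to V\to A\xrightarrow{\ \epsilon\ }K\to0. \]
The map $K[X]\to A$ has kernel $T$. Write $\hat x$ for the image of $x\in X$, so that $\epsilon(\hat x)=1$.

Let $M$ be the kernel of $\epsilon\otimes\epsilon:A\otimes A\to K$. It sits in an exact sequence
\[ 0\to V\otimes A\to M\to V\to0. \]
By Lemma~\ref{lem:tensor}, $V\otimes A$ embeds in a $D$-space $W$. Pushing out, we embed $M$ in an extension of $V$ by $W$, which is a $D$-space by Proposition~\ref{prop:ext}. The module map $K[X]\to A\otimes A$ given by $x\mapsto\hat x\otimes\hat x$ sends $\Delta$ into $M$, so it kills $T$. That is,
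\begin{equation}\label{eq:comult}
\sum_xk_x\hat x=0\quad\Longrightarrow\quad\sum_xk_x\,\hat x\otimes\hat x=0.
\end{equation}

It follows that the distinct vectors $\hat x$ are linearly independent over $K$. Indeed, suppose $\hat x_0=\sum_{i=1}^nk_i\hat x_i$, with the $\hat x_i$ independent and the $k_i$ non-zero. By \eqref{eq:comult},
\[ \sum_{i,j}k_ik_j\,\hat x_i\otimes\hat x_j=\sum_ik_i\,\hat x_i\otimes\hat x_i. \]
So $n\leq1$, and applying $\epsilon$ gives $\hat x_0=\hat x_1$.

Hence $T$ is spanned by the differences $gH-g'H$ which it contains. Such a difference lies in $T$ if and only if $\partial(g^{-1}g')\in\linspan\partial H$, that is, $g^{-1}g'\in\cl(H)$. These differences span $I_{\cl(H)}/I_H$.
\end{proof}

\section{Independence and free amalgamation}

One direction of the comparison with free amalgams holds in the generality of the previous section.

\begin{proposition}\label{prop:amalg}
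Let $G$ be locally indicable, with Hughes-free division ring $D$. Let $C$ be closed, and let $A,B$ be subgroups containing $C$. If $A\ind_CB$ then $\langle A,B\rangle=A*_CB$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:rigid}, $I_G/I_C$ embeds in $(D\otimes_{K[G]}I_G)/\linspan\partial C$. The submodules $I_A/I_C$ and $I_B/I_C$ are sent into the images of $\linspan\partial A$ and $\linspan\partial B$. These images meet trivially, so $I_A\cap I_B=I_C$.

Consider the graph with vertex set $G/A\sqcup G/B$ and edge set $G/C$, in which $gC$ joins $gA$ to $gB$. The kernel of its boundary map $K[G/C]\to K[G/A]\oplus K[G/B]$ is $(I_A\cap I_B)/I_C=0$, so it is a forest. The group $\langle A,B\rangle$ acts on the component containing the edge $C$, with that edge as a fundamental domain. The result follows by Bass--Serre theory.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
Put $R=K[F]$. Let $C$ be any closed subgroup, and let $V=D\otimes_R(I_F/I_C)$. By Proposition~\ref{prop:ext},
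\[ \Hom_D(\Tor_1^R(D,V),D)\cong\Ext^1_R(V,D)=0, \]
so $\Tor_1^R(D,V)=0$. By Theorem~\ref{thm:rigid}, $I_F/I_C$ embeds in $V$. Since $\Tor_2^R$ vanishes, by Fact~\ref{fact:fir}, we get $\Tor_1^R(D,I_F/I_C)=0$. Thus $D\otimes_RI_C\to D\otimes_RI_F$ is injective. Its domain has dimension $\rk C$ and its image is $\linspan\partial C$, so
\begin{equation}\label{eq:closed}
\rk C=d(C).
\end{equation}

For (1), apply this to $C=\cl(X)$ to get $\rk\cl(X)=d(X)$. If $X\subseteq L$ then $\partial X$ lies in the span of $\partial$ of a basis of $L$, so $d(X)\leq\rk L$. This proves the formula. So $d$ does not depend on $K$ on finite sets, and these values determine $\cl$ and $\ind$.

For (2), note that by (1) a finitely generated subgroup $H$ is strong if and only if $\rk H=d(H)$. By \eqref{eq:closed}, $\rk C=d(C)\leq d(A)$ is finite. By definition, $A\ind_CB$ holds if and only if
\[ d(\langle A,B\rangle)=d(A)+d(B)-d(C)=\rk A+\rk B-\rk C. \]
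If $\langle A,B\rangle=A*_CB$ then, comparing Euler characteristics, the right-hand side is $\rk\langle A,B\rangle$. So in that case independence is equivalent to $\langle A,B\rangle$ being strong. By Proposition~\ref{prop:amalg}, independence implies that we are in that case, which completes the proof.
\end{proof}

\end{document}
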